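\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\def\E{{\mathbb{E}}}
\def\F{{\mathbb{F}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\LL{L\log\log L}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\numberwithin{equation}{section}

\title[The optimal Orlicz class for free group actions]{The optimal Orlicz class in the ergodic theorem for free group actions on noncommutative spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 46L53, 46L55; Secondary 37A30, 46L51}
\keywords{Noncommutative ergodic theorems, spherical averages, Orlicz spaces, entropy}

\begin{document}
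\maketitle

\begin{abstract}
Let a free group act on a finite von Neumann algebra by trace preserving automorphisms. We prove that the averages $s_{2n}(x)$ over spheres of even radius converge bilaterally almost uniformly for every $x$ in $\LL$, and that no larger Orlicz class has this property. The best known sufficient conditions were $L\log^2L$ in general and $L\log L$ for actions on probability spaces, so the result is also new in the classical case. Rota's theorem is replaced in the proof by a Harnack inequality whose error term is controlled by the loss of entropy.
\end{abstract}

\section{Introduction}

Every pointwise ergodic theorem raises the question of the largest class of functions to which it applies. For one transformation this class is $L^1$, by Birkhoff's theorem, and the work of Lance \cite{Lan} and Yeadon \cite{Yea} gives the same answer on a finite von Neumann algebra. For spherical averages on free groups the question has remained open, even for actions on probability spaces.

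Let $\F_d$ be the free group on $g_1,\dots,g_d$, with $d\geq2$. Write $\mathcal S_n$ for the set of words of length $n$ and $\F_d^{(2)}$ for the subgroup of words of even length. An action $w\mapsto\sigma_w$ on a von Neumann algebra $A$ defines the averages
$$s_n(x)=\frac1{\#\mathcal S_n}\sum_{w\in\mathcal S_n}\sigma_w(x).$$
For measure preserving actions on a probability space, Nevo and Stein \cite{NS} proved that $s_{2n}(f)$ converges almost everywhere when $f\in L^p$, $p>1$. Two later results bound the possible endpoint from both sides.

\begin{thm*}[\textbf{Bufetov \cite{Buf}, Tao \cite{Tao}}]
For every probability preserving action of $\F_d$ and every $f\in L\log L$, the sequence $(s_{2n}(f))$ converges almost everywhere. There exist such an action of $\F_2$ and $f\in L^1$ for which it is almost everywhere unbounded.
\end{thm*}

In the noncommutative setting, the Ces\`aro means of the $s_n$ were treated by Walker \cite{Wal} for bounded $x$, and by Chilin, Litvinov and Skalski \cite{CLS} in tracial $L^1$-spaces. The spheres themselves are the subject of the following theorem.

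\begin{thm*}[\textbf{Anantharaman-Delaroche \cite{AD}}]
Suppose that the action preserves a faithful normal state of $A$. For $p>1$ and $x\in L^p(A)$, the sequence $(s_{2n}(x))$ converges bilaterally almost surely to the conditional expectation of $x$ on the $\F_d^{(2)}$-invariant elements.
\end{thm*}

Like Bufetov's, this proof rests on Rota's theorem \cite{Rot} about the products $P^n(P^\star)^n$. When the state is a trace, Hu \cite{Hu} extended the noncommutative Rota theorem to $L\log^2L$, which gives the same class for $(s_{2n})$. That route stops there: Ghorui, Mondal and Ray \cite{GMR} showed that the noncommutative Rota theorem fails in $L\log^\alpha L$ for all $\alpha<2$. They also observed that the convexity hypothesis of \cite{Bik}, where the class $L\log L$ was announced, confines that result to the spaces $L^p$, $p>1$.

We determine the exact endpoint. Put
$$\Phi(s)=s\log\log(16+s),$$
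and let $\LL(A)$ be the space of $x\in L^1(A,\tau)$ with $\tau(\Phi(|x|))<\infty$.

\begin{thm*}[\textbf{Endpoint Nevo-Stein theorem}]
Let $\F_d$ act on a von Neumann algebra $A$, preserving a faithful normal tracial state $\tau$, and let $x\in\LL(A)$.
\begin{itemize}
\item[(i)] The sequence $(s_{2n}(x))$ converges bilaterally almost uniformly to the conditional expectation of $x$ on the $\F_d^{(2)}$-invariant elements.
\item[(ii)] If $x\geq0$ and $\lambda>0$, there is a projection $e\in A$ such that
$$\tau(1-e)\leq Cd\,\tau\big(\Phi(x/\lambda)\big)\quad\text{and}\quad \sup_n\|es_n(x)e\|_\infty\leq\lambda,$$
where $C$ is an absolute constant.
\end{itemize}
The class $\LL$ is optimal, in the following sense.
\begin{itemize}
\item[(iii)] Let $\Psi$ be a Young function with $\liminf_{s\to\infty}\Psi(s)/\Phi(s)=0$. For every $d\geq2$ there are a probability preserving action of $\F_d$ and $f\geq0$ such that $\int\Psi(f)<\infty$ and $\limsup_ns_{2n}(f)=+\infty$ almost everywhere.
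\end{itemize}
\end{thm*}

Thus the Nevo-Stein theorem holds on an Orlicz class if and only if that class is contained in $\LL$. The criterion is the same for probability spaces and for finite von Neumann algebras, in contrast with Rota's theorem. The trace enters the proof as well as the definition of the class, and we add nothing to \cite{AD} for non-tracial states.

We keep Bufetov's Markov operator $P$, and use that $P^2$ is a product of two self-adjoint operators close to conditional expectations. For such a product $Q$ we show that the iterates $Q^n(x)$ at comparable times dominate one another, up to an error whose trace is bounded by the entropy lost meanwhile. If $0\leq x\leq\exp(L)$, the errors add up to $O(L)\tau(x)$, which already gives the class $L\log L$. To gain a further logarithm, we show that $O(L^2)$ times in each dyadic range suffice. At these times, outside a small projection, $Q^n(x)$ is dominated by an ergodic average and a supersolution bounded by a power of $L$. The entropy of this supersolution is only $O(\log L)\tau(x)$.

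The closest earlier result of this kind known to us is the bound $O(\log n)$ of Spector and Stockdale \cite{SS} for the weak $(1,1)$ norm of the heat maximal operator of $\R^n$. They too compare with ergodic averages, by a different method (partial balayage and Mellin transforms). Our Lemma \ref{liyau} is a substitute for the Li-Yau inequality \cite{LY}. Its proof pairs a forward and a backward evolution, as is classical for reverse Poincar\'e inequalities \cite{BGL}. The example for (iii) uses the time delays of Ornstein \cite{Orn} and Tao \cite{Tao}.

Section 2 fixes the setting, and Section 3 contains the Harnack inequality. Section 4 gives the maximal inequality and the convergence theorem for $Q$. In Section 5 we deduce (i) and (ii), together with an $\LL$ version of Stein's maximal theorem \cite{Ste,JX} for factorizable Markov operators and semigroups. Section 6 proves (iii).

\section{Preliminaries}

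Throughout, $B$ is a von Neumann algebra with a faithful normal tracial state. All such states are written $\tau$. The letter $C$ denotes absolute constants, which may change from line to line.

\subsection{Orlicz spaces and almost uniform convergence}
The function $\Phi$ is convex and satisfies $s\leq\Phi(s)\leq C(s+s^2)$ and $\Phi(2s)\leq4\Phi(s)$. Hence $\LL(B)$ is a Banach space for the Luxemburg norm $\|\cdot\|_\Phi$, it is spanned by its positive elements, and $B$ is dense in it. The inclusions $L^2\subset\LL\subset L^1$ are continuous, and $\tau(\Phi(|x|))\leq\|x\|_\Phi$ when $\|x\|_\Phi\leq1$.

A sequence $(x_n)$ in $L^1(B)$ converges to $x$ {\it bilaterally almost uniformly} (b.a.u.) if, for each $\varepsilon>0$, some projection $e\in B$ satisfies $\tau(1-e)\leq\varepsilon$ and $\|e(x_n-x)e\|_\infty\to0$. In the commutative case this is convergence almost everywhere.

We shall often use the inequality
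\begin{equation}\label{split}
(v+w)^*b(v+w)\leq2v^*bv+2w^*bw\qquad(b\geq0),
\end{equation}
and the fact that $\tau(F(b))\leq\tau(F(b'))$ when $F$ is increasing and $b\leq b'$.

\subsection{Markov operators}
A {\it Markov operator} is a normal unital completely positive map $Q:B\to B$ that preserves $\tau$. It extends to $L^1(B)$. We write $Q^\star$ for its adjoint on $L^2(B)$ and $\E_Q$ for the conditional expectation on its fixed point algebra. For $b\in B_+$ we have Jensen's inequalities
\begin{align}
\tau(F(Qb))&\leq\tau(F(b))&&\text{for $F$ convex},\label{jensen}\\
Q(\phi(b))&\leq\phi(Qb)&&\text{for $\phi$ operator concave \cite{Cho}}.\label{choi}
\end{align}
The ergodic averages of $Q$ are denoted by $M_n=\frac1n\sum_{k=0}^{n-1}Q^k$.

\begin{thm}[Yeadon \cite{Yea}]\label{yeadon}
For $x\in L^1(B)_+$ and $\lambda>0$ there is a projection $e\in B$ with $\tau(1-e)\leq C\tau(x)/\lambda$ and $eM_n(x)e\leq\lambda$ for all $n\geq1$.
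\end{thm}

Following \cite{AD}, a Markov operator $W$ is {\it factorizable} if $W=j_0^\star j_1$, where $j_0,j_1$ are normal unital trace preserving homomorphisms from $B$ into another finite von Neumann algebra. Conditional expectations are factorizable \cite[Lemma 6.4]{AD}. So is an average of trace preserving automorphisms $\alpha_1,\dots,\alpha_q$: take $j_0(b)=(b,\dots,b)$ and $j_1(b)=(\alpha_1b,\dots,\alpha_qb)$.

\begin{defn}\label{alt}
A {\it relaxed expectation} is a factorizable Markov operator of the form $W=E+\theta(\Id-E)$, where $E$ is a trace preserving conditional expectation and $-1/3\leq\theta\leq1/3$. An {\it alternating operator} is a product $Q=W'W$ of two relaxed expectations.
\end{defn}

\begin{exs}\label{examples}
{\bf(a)} A product of two conditional expectations is alternating.

{\bf(b)} Let $\F_d$ act on $(A,\tau)$. Put $q=2d-1$, $I=\{\pm1,\dots,\pm d\}$, $g_{-i}=g_i^{-1}$ and $\sigma_i=\sigma_{g_i}$. Give $B=A^I$ the trace $\frac1{2d}\sum_i\tau(b_i)$ and define
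$$W(b)_i=\frac1q\sum_{j\neq i}b_j,\qquad U(b)_i=\sigma_i(b_{-i}).$$
Then $W$ is the average of the $q$ non-trivial powers of a cyclic permutation of the coordinates. It equals $E-\frac1q(\Id-E)$, where $E$ is the expectation on the constant families. The map $U$ is an involutive trace preserving automorphism. Bufetov's operator \cite{Buf,AD} is
$$P=UW,\qquad P(b)_i=\frac1q\sum_{j\neq-i}\sigma_i(b_j).$$
Therefore $P^2=(UWU)W$ is alternating.
\end{exs}

\subsection{Entropy and logarithmic truncations}
For $s\geq0$ and $\nu>0$ we set
$$\eta(s)=(1+s)\log(1+s)-s,\qquad\phi_\nu(s)=\nu\log(1+s/\nu).$$
The {\it entropy} of $u\in B_+$ is $\Ent(u)=\tau(\eta(u))$. It decreases under Markov operators, and since $\eta'(s)=\log(1+s)$,
\begin{equation}\label{entbound}
0\leq\Ent(u)\leq\log(1+\|u\|_\infty)\,\tau(u).
\end{equation}
The function $\phi_\nu$ is operator concave and $\nu s/(\nu+s)\leq\phi_\nu(s)\leq s$. Thus $\tau(\phi_\nu(u))$ increases under Markov operators. The next lemma says that this increase is almost subadditive.

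\begin{lem}\label{subadd}
Let $V$ be a product of factorizable Markov operators, and put $D(b)=\tau(\phi_\nu(Vb))-\tau(\phi_\nu(b))$. Then $D(b+b')\leq2D(b)+2D(b')$ for all $b,b'\in B_+$.
\end{lem}

\begin{proof}
The inequalities for the successive factors add up, so we may assume that $V=j_0^\star j_1$. For $0\leq r\leq1$, put
$$b_r=(1-r)j_0(Vb)+rj_1(b),\qquad\delta(b)=b_1-b_0,\qquad R_r(b)=(\nu+b_r)^{-1}.$$
Since $b_0$ is the conditional expectation of $b_1$ on $j_0(B)$, the derivative of $r\mapsto\tau(\phi_\nu(b_r))$ vanishes at $0$. Taylor's formula gives
$$D(b)=\nu\int_0^1(1-r)\,\tau\big(R_r(b)\delta(b)R_r(b)\delta(b)\big)\,dr.$$
For $R\geq0$, the expression $\tau(R\delta R\delta)=\|R^{1/2}\delta R^{1/2}\|_2^2$ is a positive quadratic form in the self-adjoint variable $\delta$, and it increases with $R$. The result follows, because $\delta$ is linear and $R_r(b+b')$ is dominated by both $R_r(b)$ and $R_r(b')$.
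\end{proof}

\section{A Harnack inequality for alternating operators}

In this section and the next, $Q=W'W$ is an alternating operator on $B$. We first examine a single factor.

\begin{lem}\label{onestep}
Let $W=E+\theta(\Id-E)$ be a relaxed expectation, $u\in B_+$ and $0\leq z\leq1$. Put $f=1+u$, $\xi=f^{1/2}$, $\xi'=(Wf)^{1/2}$, $\zeta=E\xi$ and
$$\delta=\Ent(u)-\Ent(Wu),\qquad v=\tau\big(W(f)z^2\big)-\tau\big(f(Wz)^2\big).$$
Then $v\geq0$ and
$$\|\xi-\zeta\|_2^2+\|\xi'-\zeta\|_2^2\leq\tfrac32\delta,\qquad\|\zeta(z-Ez)\|_2^2\leq C(v+\delta).$$
\end{lem}

\begin{proof}
Write $b^\circ=b-Eb$ and $W=j_0^\star j_1$. Let $m$ be the joint spectral measure, at the vector $1$, of left multiplication by $j_1(f)$ and right multiplication by $j_0(Wf)$. Thus $\int F(s)G(t)\,dm=\tau\big(W(F(f))\,G(Wf)\big)$. Since $s\log(s/t)-s+t\geq(\sqrt s-\sqrt t)^2$, we get
\begin{align*}
\delta&=\int\big(s\log(s/t)-s+t\big)\,dm\geq\|\xi\|_2^2+\|\xi'\|_2^2-2\tau\big(W(\xi)\xi'\big)\\
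&=\|E\xi-E\xi'\|_2^2+\|\xi^\circ\|_2^2+\|(\xi')^\circ\|_2^2-2\theta\,\tau\big(\xi^\circ(\xi')^\circ\big).
\end{align*}
As $|\theta|\leq1/3$, this proves the first estimate.

By Kadison's inequality, $V=W(z^2)-(Wz)^2$ satisfies $0\leq V\leq1$. We have $v=\tau(fV)=\|\xi V^{1/2}\|_2^2$ and $E(V)=(1-\theta^2)E\big((z^\circ)^2\big)$. Since $\zeta$ lies in the range of $E$,
$$(1-\theta^2)\|\zeta z^\circ\|_2^2=\tau(\zeta^2V)=\|\zeta V^{1/2}\|_2^2\leq2v+2\|\xi-\zeta\|_2^2\leq2v+3\delta.\qedhere$$
\end{proof}

\begin{lem}\label{liyau}
For $u\in B_+$ and $n\geq2$ there is $c\in B_+$ such that
$$\pm(n-1)\big(Q^{n+1}u-Q^nu\big)\leq\tfrac12(1+Q^nu)+c$$
and $\tau(c)\leq C\big(\Ent(u)-\Ent(Q^nu)\big)$.
\end{lem}

\begin{proof}
Let $W_k=E_k+\theta_k(\Id-E_k)$ be $W$ for even $k$ and $W'$ for odd $k$. Fix a projection $z$, and define
$$f_0=1+u,\quad f_{k+1}=W_kf_k,\qquad z_{2n}=z,\quad z_k=W_kz_{k+1}.$$
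Thus $f_{2n}=1+Q^nu$. For $0\leq k<2n$, let $\xi_k=f_k^{1/2}$, $\zeta_k$, $\delta_k$ and $v_k$ be the quantities of Lemma \ref{onestep} for $W_k$, $f_k$ and $z_{k+1}$. Put $y_k=z_{k+1}-E_kz_{k+1}$. Then $\|y_k\|_\infty\leq1$ and $\tau(\zeta_k^2y_k)=0$. By telescoping,
\begin{equation}\label{tele}
\sum_k\delta_k=\Ent(u)-\Ent(Q^nu),\qquad\sum_kv_k\leq\tau(f_{2n}z).
\end{equation}

Put $X=\tau((f_{2n+2}-f_{2n})z)$ and let $k\in\{2,4,\dots,2n-2\}$. Since $W$ and $W'$ are self-adjoint, $X=\tau((f_{k+2}-f_k)z_k)$. We have $z_k-E_kz_k=\theta_ky_k$ and, because $E_{k+1}=E_{k-1}$, also $z_k-E_{k+1}z_k=y_{k-1}$. Splitting $f_{k+2}-f_k$ at $f_{k+1}$, we obtain
$$-X=(1-\theta_k)\theta_k\,\tau\big((\xi_k^2-\zeta_k^2)y_k\big)+(1-\theta_{k+1})\,\tau\big((\xi_{k+1}^2-\zeta_{k-1}^2)y_{k-1}\big).$$
For self-adjoint $\xi,\zeta,y$ with $\|y\|_\infty\leq1$, one has
$$|\tau((\xi^2-\zeta^2)y)|\leq2\|\xi-\zeta\|_2\|\zeta y\|_2+\|\xi-\zeta\|_2^2.$$
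By Lemma \ref{onestep}, $\|\xi_k-\zeta_k\|_2^2$ and $\|\xi_{k+1}-\zeta_{k-1}\|_2^2$ are at most $C(\delta_{k-1}+\delta_k)$; for the second, pass through $\zeta_k$ and $\xi_k$. The same lemma gives $\|\zeta_jy_j\|_2^2\leq C(v_j+\delta_j)$. It follows that
$$|X|\leq\tfrac12(v_{k-1}+v_k)+C(\delta_{k-1}+\delta_k).$$
Summing over the $n-1$ values of $k$ and using (\ref{tele}), we find
$$(n-1)|X|\leq\tfrac12\tau(f_{2n}z)+C\big(\Ent(u)-\Ent(Q^nu)\big).$$
Let $c_\pm$ be the positive part of $\pm(n-1)(f_{2n+2}-f_{2n})-\frac12f_{2n}$. The choice $z=\supp c_\pm$ bounds $\tau(c_\pm)$, and $c=c_++c_-$ has the required properties.
\end{proof}

For an integer $T\geq1$ we put $\ell_T(u)=\Ent(Q^Tu)-\Ent(Q^{16T}u)$. Then
\begin{equation}\label{sumell}
\sum_{j\geq0}\ell_{2^jT}(u)\leq4\Ent(u).
\end{equation}

\begin{thm}[\textbf{Harnack inequality}]\label{harnack}
Let $u\in B_+$, and let $J\subset[3T,16T]$ be an interval with integer endpoints, of length $|J|$. There is $a\in B_+$ such that $\tau(a)\leq C\frac{|J|}T\ell_T(u)$ and
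$$Q^nu\leq C(1+Q^{n'}u)+a\qquad\text{for all integers }n,n'\in J.$$
\end{thm}

\begin{proof}
Put $f_k=1+Q^ku$. For $3T\leq k<16T$, apply Lemma \ref{liyau} to $Q^Tu$ with $n=k-T$. It gives $c_k\geq0$ with $\tau(c_k)\leq C\ell_T(u)$ and $\pm T(f_{k+1}-f_k)\leq\frac12f_k+c_k$. So each of $f_k$ and $f_{k+1}$ is at most $(1+1/T)$ times the other, plus $2c_k/T$. Iterate, and take $a=\frac CT\sum_{k,k+1\in J}c_k$.
\end{proof}

\begin{cor}\label{local}
Let $0\leq u\leq H$ and $\varepsilon>0$, and let $T\geq1$, $N\geq2$ be integers. There is $a\in B_+$ such that $Q^nu\leq\varepsilon+a$ for all $n\in\{0,T,2T\}\cup[3T,NT]$, and
$$\tau(a)\leq C\big(\log N+\log(1+H/\varepsilon)\big)\tau(u).$$
\end{cor}

\begin{proof}
Let $C_0$ be the constant of Theorem \ref{harnack} and $\kappa=\varepsilon/C_0$. For $0\leq j\leq\log_2N$, put $T_j=2^jT$ and apply that theorem to $u/\kappa$ on $[3T_j,6T_j]$. On this interval $Q^nu\leq\varepsilon+C_0Q^{3T_j}u+\kappa a_j$, with $\tau(a_j)\leq C\ell_{T_j}(u/\kappa)$. Take
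$$a=u+Q^Tu+Q^{2T}u+\sum_j\big(C_0Q^{3T_j}u+\kappa a_j\big),$$
and use (\ref{sumell}) and (\ref{entbound}).
\end{proof}

\section{Alternating operators on $\LL$}

The main estimate concerns a bounded element, and depends on its norm only through an iterated logarithm.

\begin{thm}[\textbf{Domination by ergodic averages}]\label{dom}
Let $L\geq2$ be a power of $2$ and $0\leq x\leq\exp(L)$. There exist $a\in L^1(B)_+$, a projection $p\in B$ and elements $r_n\in pB_+p$ such that
$$Q^nx\leq C(1+M_{3n+1}x)+a+r_n\qquad(n\geq0),$$
$$\tau(a)\leq C(\log L)\,\tau(x),\qquad\tau(p)\leq C\tau(x)/L.$$
\end{thm}

We postpone the proof and draw the consequence that we need.

\begin{cor}\label{main}
Let $x\in\LL(B)$.
\begin{itemize}
\item[(a)] If $x\geq0$ and $\lambda>0$, there is a projection $e\in B$ with $\tau(1-e)\leq C\tau(\Phi(x/\lambda))$ and $eQ^n(x)e\leq\lambda$ for all $n\geq0$.
\item[(b)] The sequence $(Q^nx)$ converges b.a.u. to $\E_Qx$.
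\end{itemize}
Moreover, the fixed points of $Q$ are the common fixed points of the two conditional expectations $E,E'$ associated with $W,W'$.
\end{cor}

\begin{proof}
(a) By homogeneity and the doubling property of $\Phi$, it is enough to obtain $eQ^n(x)e\leq C$ with $\tau(1-e)\leq C\tau(\Phi(x))$. Put $t_0=1$ and $t_k=\exp(2^k)$ for $k\geq1$. Write $x=\sum_{k\geq0}x^{(k)}$, where $x^{(0)}=x1_{[0,1]}(x)$ and $x^{(k)}=x1_{]t_{k-1},t_k]}(x)$. Then $\sum_kk\,\tau(x^{(k)})\leq C\tau(\Phi(x))$.

For $k\geq1$, apply Theorem \ref{dom} to $2^kx^{(k)}$ with $L=2^{k+1}$, and divide by $2^k$. We get
$$Q^nx^{(k)}\leq C\big(2^{-k}+M_{3n+1}x^{(k)}\big)+a_k+r_{k,n},$$
where $\tau(a_k)\leq Ck\,\tau(x^{(k)})$, and the $r_{k,n}$ are supported by a projection $p_k$ with $\tau(p_k)\leq C\tau(x^{(k)})$. Let $a=\sum_ka_k$, and let $e_0$ be given by Theorem \ref{yeadon} for $x$ and $\lambda=1$. The projection
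$$e=e_0\wedge1_{[0,1]}(a)\wedge\bigwedge_k(1-p_k)$$
satisfies $\tau(1-e)\leq C\tau(\Phi(x))$ and $eQ^n\big(\sum_{k\leq m}x^{(k)}\big)e\leq C$. It remains to let $m\to\infty$ in $L^1$.

(b) We have $\|b\|_2^2-\|Wb\|_2^2=(1-\theta^2)\|b-Eb\|_2^2\geq\frac12\|b-Wb\|_2^2$, and likewise for $W'$. This identifies the fixed points of $Q$ and gives
\begin{equation}\label{l2}
\|b-Qb\|_2^2\leq4\big(\|b\|_2^2-\|Qb\|_2^2\big).
\end{equation}
Hence $\sum_n\|Q^n(b-Qb)\|_2^2<\infty$. By Chebyshev's inequality, $Q^n(b-Qb)\to0$ b.a.u. Consequently $Q^ny\to\E_Qy$, b.a.u. and in $L^2$, for all $y$ in $\mathcal D=\E_Q(B)+(\Id-Q)B$. For $b\in B$, the elements $b-M_nb+\E_Qb$ belong to $\mathcal D$ and tend to $b$ in $L^2$, by the mean ergodic theorem. So $\mathcal D$ is dense in $\LL(B)$, and $Q^n\to\E_Q$ strongly on $L^1$.

Let $x$ be self-adjoint and $0<\varepsilon<1$. Choose self-adjoint $y_k\in\mathcal D$ with $\|x-y_k\|_\Phi\leq4^{-k}\varepsilon$. Applying (a) to the positive and negative parts of $x-y_k$, we find $e_k$ with $\tau(1-e_k)\leq C2^{-k}\varepsilon$ and $\|e_kQ^n(x-y_k)e_k\|_\infty\leq2^{-k}$ for all $n$. The same bound holds for the $L^1$-limit $\E_Q(x-y_k)$. After shrinking $e_k$ slightly, we may also assume that $\|e_k(Q^ny_k-\E_Qy_k)e_k\|_\infty\to0$. Then $e=\bigwedge_ke_k$ satisfies $\tau(1-e)\leq C\varepsilon$ and $\|e(Q^nx-\E_Qx)e\|_\infty\to0$.
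\end{proof}

\begin{proof}[Proof of Theorem \ref{dom}]
We write $x_n=Q^nx$ and set
$$K=L^2,\qquad\mu=L^4.$$
The letter $T$ runs over $1,2,4,\dots$, and $\ell_T=\ell_T(x)$. By (\ref{sumell}) and (\ref{entbound}),
\begin{equation}\label{total}
\sum_T\ell_T\leq CL\,\tau(x).
\end{equation}
For $n\leq5$ we have $x_n\leq16M_{3n+1}x$. In the first three steps we fix $T$ and treat the range $6T\leq n<12T$. Put $\Delta=\max(1,T/K)$, and let $\Gamma$ be the set of multiples of $\Delta$ in this range. It has at most $6K$ elements.

\smallskip
{\it Step 1: reduction to the times in $\Gamma$.} We claim that there is $a_T^{(1)}\geq0$ with $\tau(a_T^{(1)})\leq C\ell_T/L$ and
\begin{equation}\label{step1}
x_{n+j}\leq C(1+x_n)+a_T^{(1)}\qquad(n\in\Gamma,\ 0\leq j<\Delta).
\end{equation}
This is trivial if $\Delta=1$. Otherwise, Theorem \ref{harnack} on $[3T,3T+\Delta]$ gives $x_{3T+j}\leq C(1+x_{3T})+c$, with $\tau(c)\leq C\ell_T/K$. Let $H=\exp(L)$ and $\pi=1_{[0,H]}(c)$. By (\ref{split}) and $x\leq H$,
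$$x_{3T+j}\leq2\pi x_{3T+j}\pi+2H(1-\pi),\qquad\pi x_{3T}\pi\leq2x_{3T}+2H(1-\pi).$$
Therefore $x_{3T+j}\leq C(1+x_{3T}+c')$, where $c'=\pi c+H(1-\pi)=\min(c,H)$. Now apply $Q^{n-3T}$, noting that $3T\leq n-3T\leq9T$. Corollary \ref{local}, with $\varepsilon=1$ and $N=9$, dominates all the $Q^{n-3T}c'$ by $1$ plus a single element of trace at most $CL\,\tau(c)\leq C\ell_T/L$. This proves the claim.

\smallskip
{\it Step 2: truncation.} Put $\bar x_T=M_1M_2M_4\cdots M_T\,x$. This is a convex combination of the $x_k$ with $0\leq k<2T$, and its coefficients are at most $1/T$. Define
$$y_n=Q^n\bar x_T,\qquad G_n=x_n+y_n,\qquad h_n=\phi_\mu(G_n).$$
These elements depend on $T$. Note that $G_{n+k}=Q^kG_n$, and that
\begin{equation}\label{ybound}
y_n\leq16M_{16T}x\qquad(n<12T).
\end{equation}
Apply Theorem \ref{harnack} on $[3T,16T]$ and average over $n'$. We obtain $c\geq0$ with $\tau(c)\leq C\ell_T$ and $x_n\leq C(1+y_n)+c$ for $n\in\Gamma$. With $c''=(c-\mu)_+$, this gives
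$$x_n\leq C(\mu+y_n)+c'',\qquad\tau(\supp c'')\leq C\ell_T/\mu.$$

Fix $n\in\Gamma$ and put $v=\mu(\mu+G_n)^{-1}$, $w=1-v$. By (\ref{split}), we have $x_n\leq2vx_nv+2wx_nw$ and $wy_nw\leq2y_n+2vy_nv$. Hence
$$x_n\leq C\big(vG_nv+\mu w^2+y_n\big)+2wc''w.$$
Since $vG_nv+\mu w^2=\mu G_n(\mu+G_n)^{-1}\leq h_n$, we arrive at
\begin{equation}\label{step2}
x_n\leq C(h_n+y_n)+r'_n,\qquad r'_n=2wc''w.
\end{equation}
The support of $r'_n$ is equivalent to a subprojection of $\supp c''$. So $p_T=\bigvee_{n\in\Gamma}\supp r'_n$ satisfies
\begin{equation}\label{rank}
\tau(p_T)\leq CK\ell_T/\mu=C\ell_T/L^2.
\end{equation}

\smallskip
{\it Step 3: the supersolution $(h_n)$.} We have $0\leq h_n\leq H_1$, where $H_1=2L^5$, and $Q^kh_n\leq h_{n+k}$ by (\ref{choi}). For $\nu>0$, put
$$D_T(\nu)=\tau(\phi_\nu(G_{32T}))-\tau(\phi_\nu(G_T)).$$
For $m=T+\Delta,T+2\Delta,\dots,12T$, let $u_m=h_m-Q^\Delta h_{m-\Delta}$. There are at most $11K$ such indices. We have $0\leq u_m\leq H_1$ and $\sum_m\tau(u_m)\leq D_T(\mu)$, and
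\begin{equation}\label{duhamel}
h_n=Q^{n-T}h_T+\sum_{m\leq n}Q^{n-m}u_m\qquad(n\in\Gamma).
\end{equation}
Here $n-m$ is a multiple of $\Delta$, at most $11K\Delta$. Apply Corollary \ref{local} to each $u_m$, with $\Delta$ in place of $T$, $N=11K$ and $\varepsilon=1/N$. The sum in (\ref{duhamel}) is then dominated by $1+a_T^{(2)}$, where $a_T^{(2)}\geq0$ and
\begin{equation}\label{a2}
\tau(a_T^{(2)})\leq C(\log L)\,D_T(\mu).
\end{equation}

For the first term of (\ref{duhamel}), apply Theorem \ref{harnack} to $h_T$ on $[5T,11T]$, and average over $5T\leq n'<6T$. Since $Q^{n'}h_T\leq G_{T+n'}$, we get from (\ref{ybound})
$$Q^{n-T}h_T\leq C(1+M_{16T}x)+a_T^{(3)}\qquad(n\in\Gamma),$$
where $a_T^{(3)}\geq0$ and $\tau(a_T^{(3)})\leq C\big(\Ent(h_T)-\Ent(Q^{31T}h_T)\big)$. Now $Q^{31T}h_T\leq h_{32T}\leq H_1$, and $s\mapsto s\log(1+H_1)-\eta(s)$ increases on $[0,H_1]$. Thus
$$\Ent(h_{32T})-\Ent(Q^{31T}h_T)\leq\log(1+H_1)\,D_T(\mu).$$
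To compare $\Ent(h_T)$ with $\Ent(h_{32T})$, we use the function
$$F=-\eta\circ\phi_\mu-2\int_1^\mu\phi_\nu\,\frac{d\nu}\nu.$$
It is convex. Indeed $\phi_\mu''\leq0$ and $1+\phi_\mu(s)\geq(1+s)\phi_\mu'(s)$, so that
$$(\eta\circ\phi_\mu)''(s)\leq\frac{\phi_\mu'(s)^2}{1+\phi_\mu(s)}\leq\frac\mu{(1+s)(\mu+s)}\leq2\int_1^\mu\frac{d\nu}{(\nu+s)^2},$$
while $\phi_\nu''(s)=-\nu/(\nu+s)^2$. By (\ref{jensen}), $\tau(F(G_{32T}))\leq\tau(F(G_T))$, which reads
$$\Ent(h_T)-\Ent(h_{32T})\leq2\int_1^\mu D_T(\nu)\,\frac{d\nu}\nu.$$
Altogether,
\begin{equation}\label{a3}
\tau(a_T^{(3)})\leq C(\log L)\,D_T(\mu)+C\int_1^\mu D_T(\nu)\,\frac{d\nu}\nu.
\end{equation}

\smallskip
{\it Step 4: summation over $T$.} Fix $\nu>0$ and put
$$\alpha_T=\tau(\phi_\nu(Q^Tx)),\qquad\beta_T=\tau(\phi_\nu(Q^T\bar x_T)).$$
These numbers lie in $[0,\tau(x)]$. The element $Q^{32T}\bar x_{32T}$ is the image of $Q^{32T}\bar x_T$ under the Markov operator $M_{2T}\cdots M_{32T}$. Hence $\tau(\phi_\nu(Q^{32T}\bar x_T))\leq\beta_{32T}$. Lemma \ref{subadd}, with $V=Q^{31T}$, now gives
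$$D_T(\nu)\leq2(\alpha_{32T}-\alpha_T)+2(\beta_{32T}-\beta_T).$$
Therefore $\sum_TD_T(\nu)\leq20\,\tau(x)$ for every $\nu$.

Let $a_0=\sum_T\big(a_T^{(1)}+a_T^{(2)}+a_T^{(3)}\big)$ and $p=\bigvee_Tp_T$. By Step 1 and (\ref{total}), (\ref{rank}), (\ref{a2}), (\ref{a3}), we have $\tau(a_0)\leq C(\log L)\tau(x)$ and $\tau(p)\leq C\tau(x)/L$. Finally, let $6T\leq n<12T$, and let $n_0$ be the largest element of $\Gamma$ with $n_0\leq n$. Steps 1 to 3 give
$$x_n\leq C\big(1+M_{16T}x+a_0+r'_{n_0}\big).$$
Since $M_{16T}x\leq3M_{3n+1}x$, the theorem holds with $a=Ca_0$ and $r_n=Cr'_{n_0}$.
\end{proof}

\section{Proof of the endpoint Nevo-Stein theorem}

\begin{proof}[Proof of parts {\rm(i)} and {\rm(ii)}]
We use Example \ref{examples} (b), with $Q=P^2$. Let $\tilde x\in\LL(B)$ be the constant family equal to $x$. By induction on $n\geq1$, $P^n(\tilde x)_i$ is the average of $\sigma_w(x)$ over the words $w\in\mathcal S_n$ that begin with $g_i$. Hence
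$$s_n(x)=\frac1{2d}\sum_{i\in I}P^n(\tilde x)_i.$$
If $e=(e_i)$ is a projection of $B$, then $e'=\bigwedge_ie_i\in A$ satisfies $\tau(1-e')\leq2d\,\tau(1-e)$, and $\|e'b_ie'\|_\infty\leq\|ebe\|_\infty$ for every $b$ and $i$.

We have $P^{2n}\tilde x=Q^n\tilde x$ and $P^{2n+1}\tilde x=Q^n(U\tilde x)$. Both $\tilde x$ and $U\tilde x$ have the same distribution as $x$. So (ii) follows from Corollary \ref{main} (a).

The fixed points of $Q$ are those common to $E$ and $UEU$. They are the constant families $\tilde y$ such that $\sigma_i(y)$ does not depend on $i\in I$, that is, such that $y$ is $\F_d^{(2)}$-invariant. So (i) follows from Corollary \ref{main} (b).
\end{proof}

Example \ref{examples} (a) gives a similar improvement of Stein's maximal theorem.

\begin{cor}\label{stein}
\begin{itemize}
\item[(a)] If $S$ is a factorizable Markov operator on $B$, then parts {\rm(a)} and {\rm(b)} of Corollary \ref{main} hold for $Q=S^\star S$.
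\item[(b)] Let $(S_t)_{t\geq0}$ be a semigroup of self-adjoint factorizable Markov operators, strongly continuous on $L^1(B)$. Then the maximal inequality of Corollary \ref{main} {\rm(a)} holds for the family $(S_tx)_{t\geq0}$.
\end{itemize}
\end{cor}

\begin{proof}
In the maximal inequality it suffices to find a positive contraction $w$ in place of a projection. Indeed, if $y\geq0$ and $wyw\leq\lambda$, then $e=1_{[1/2,1]}(w)$ satisfies $eye\leq4\lambda$ and $\tau(1-e)\leq2\tau(1-w)$.

(a) Write $S=j_0^\star j_1$ and $E_k=j_kj_k^\star$. Then $j_1Q^n=(E_1E_0)^nj_1$. Let $e$ be the projection given by Corollary \ref{main} for $E_1E_0$ and $j_1(x)$, and put $w=j_1^\star(e)$. For $y=Q^nx$, the element $y^{1/2}w=j_1^\star(j_1(y)^{1/2}e)$ has norm at most $\lambda^{1/2}$. This gives the maximal inequality. The proof of convergence is unchanged, since (\ref{l2}) holds for every positive contraction of a Hilbert space.

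(b) Apply (a) to $S=S_{2^{-k-1}}$, and let $w$ be a weak$^*$ cluster point of the resulting projections as $k\to\infty$. Then $\|(S_tx)^{1/2}w\|_\infty\leq\lambda^{1/2}$ for every dyadic rational $t$. By continuity in $L^1$, $wS_t(x)w\leq\lambda$ for all $t$.
\end{proof}

On a probability space every Markov operator is factorizable. So the even powers of any self-adjoint Markov operator converge almost everywhere on $\LL$, whereas convergence can fail on $L^1$ \cite{Orn}. The corollary also applies to the Poisson semigroup of the von Neumann algebra of $\F_d$, which multiplies the group element $w$ by $\exp(-t|w|)$ and is factorizable \cite{Ric}. Approximating by finitely supported elements as in Corollary \ref{main} (b), we see that $S_tx\to x$ b.a.u. as $t\to0$ for all $x\in\LL$. The largest Orlicz class previously known for this convergence was $L\log^2L$ (see \cite{CGP}).

\section{About the optimality of $\LL$}

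Part (iii) rests on the following example, which also shows that the factor $\log L$ in Theorem \ref{dom} has the right order. We keep the notations $q$, $I$ and $g_{-i}$ of Example \ref{examples} (b).

\begin{lem}\label{lower}
There is $c>0$ with the following property. For each integer $J\geq16$ there are a probability preserving action of $\F_d$ and a function $f$ such that $0\leq f\leq q^J$, $\int f\leq1$, and $\sup_ns_{2n}(f)\geq c\log J$ on a set of measure at least $c$.
\end{lem}

\begin{proof}
{\it The action.} Let $Y=\{y\in\F_d:|y|\leq J\}$, with the uniform probability. For $1\leq i\leq d$, extend the partial bijection $y\mapsto g_iy$ of $Y$ to a permutation $\pi_i$, and put $\pi_{-i}=\pi_i^{-1}$. Call a pair $(y,i)\in Y\times I$ {\it flat} if $g_iy\notin Y$. Then $(y,i)$ is flat if and only if $(\pi_iy,-i)$ is flat, and in that case $|y|=|\pi_iy|=J$. The proportion of flat pairs is
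\begin{equation}\label{flat}
\frac{q\,\#\mathcal S_J}{(q+1)\,\#Y}\geq\frac{q-1}{q+1}\geq\frac12.
\end{equation}

Let $\Omega$ be the space of functions $\omega:\F_d\times I\to\R$ with $\omega(g_iw,-i)=-\omega(w,i)$. Give it the law under which the $\omega(w,i)$, $i>0$, are independent standard Cauchy variables. This law is invariant under the action $(g\omega)(w,i)=\omega(wg,i)$. On $X=Y\times\Omega\times(\R/J\Z)$, with the product probability, define
$$g_i(y,\omega,v)=\begin{cases}(\pi_iy,\ g_i\omega,\ v+\omega(1,i))&\text{if $(y,i)$ is flat},\\(\pi_iy,\ g_i\omega,\ v)&\text{otherwise}.\end{cases}$$
These maps preserve the measure, and those for $i$ and $-i$ are inverse to each other. So they define an action of $\F_d$. Identifying $\R/J\Z$ with $[0,J[$, we put
$$f(y,\omega,v)=q^k\quad\text{if}\quad|y|=J-k,\ \ v\in[k,k+1[,\ \ 0\leq k<J,$$
and $f=0$ elsewhere. Then $f\leq q^J$ and $\int f=\#\mathcal S_J/\#Y\leq1$.

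\smallskip
{\it A counting variable.} Let $i_1,i_2,\dots$ be a random sequence of letters, with $i_1$ uniform in $I$ and $i_{t+1}$ uniform in $I\setminus\{-i_t\}$. Put $w_t=g_{i_t}\cdots g_{i_1}$. For $\xi=(y,\omega,v)$, write $w_t\xi=(y_t,w_t\omega,v_t)$. Then $s_n(f)(\xi)$ is the mean of $f(w_n\xi)$ over the letters.

Let $\chi_t$ be the indicator that $(y_{t-1},i_t)$ is flat, and $m_t=\chi_1+\dots+\chi_t$. Let $n=n(v)$ be the even integer with $v-2<n\leq v$. Define
$$N=1_{\{v\geq J/2\}}\sum_{1\leq t\leq J/4}\chi_t\,1_{\{v_t\in[n-t,\,n-t+1[\}},$$
and let $Z(\xi)$ be the mean of $N$ over the letters. We claim that
\begin{equation}\label{ZZ}
s_{n(v)}(f)(\xi)\geq Z(\xi).
\end{equation}
Suppose that the term of index $t$ in $N$ equals $1$. Then $0\leq n-t<J$ and $|y_t|=J$. The letter that shortens $y_t$ is not $-i_t$, because $(y_t,-i_t)$ is flat. Hence, with conditional probability $q^{-(n-t)}$, each of the next $n-t$ steps shortens the word. On this event $v_n=v_t$ and $|y_n|=J-(n-t)$, so $f(w_n\xi)=q^{n-t}$. For different $t$ these events are disjoint, and (\ref{ZZ}) follows.

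\smallskip
{\it The moments of $N$.} Write $\mathbf E$ for the expectation over both $\xi$ and the letters. Given $y$, $v$ and the letters, the increments of $(v_t)$ at the flat steps are independent standard Cauchy variables, since they are read on distinct edges of the Cayley tree. A sum of $m$ of them has density $s\mapsto m/(\pi(m^2+s^2))$.

The interval $[n-t-v,n-t-v+1[$ lies in $[-3t,3t]$, and $m_t\leq t$. Therefore
$$\mathbf EN\geq\frac1{20\pi}\sum_{t\leq J/4}\frac{\mathbf E(\chi_tm_t)}{t^2}.$$
The pair $(y_{t-1},i_t)$ is uniformly distributed, so $\mathbf E\chi_t\geq1/2$ by (\ref{flat}). For each power of two $R$ with $2\leq R\leq J/4$, it follows that
$$\sum_{R/2<t\leq R}\mathbf E(\chi_tm_t)\geq\tfrac12\mathbf E\big((m_R-m_{R/2})^2\big)\geq R^2/32.$$
Summing over $R$ gives $\mathbf EN\geq C^{-1}\log J$.

For $1\leq m\leq J$, the density modulo $J$ of a sum of $m$ Cauchy variables is at most $\frac1{\pi m}+\frac1J\leq\frac2m$. Condition again on $y$, $v$ and the letters. The $m$-th flat step contributes to $N$ with probability at most $2/m$. For $m'<m$, the $m'$-th and the $m$-th flat steps both contribute with probability at most $4/(m'(m-m'))$. Hence $\mathbf E(N^2)\leq C\log^2J$.

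We have shown that $\int Z\geq C^{-1}\log J$ and $\int Z^2\leq\mathbf E(N^2)\leq C\log^2J$. The Paley-Zygmund inequality and (\ref{ZZ}) complete the proof.
\end{proof}

\begin{proof}[Proof of part {\rm(iii)}]
Choose $t_k\to\infty$ with $\Psi(t_k)\leq4^{-k}\Phi(t_k)$, so large that $J_k=\lfloor\log_qt_k\rfloor$ satisfies $J_k\geq16$ and $\log J_k\geq k$. Let $X_k$ and $f_k$ be given by Lemma \ref{lower} for $J_k$, and put $F_k=kf_k/\log J_k$. Then $F_k\leq t_k$. Since $\Psi(s)/s$ is nondecreasing,
$$\int\Psi(F_k)\leq\frac{\Psi(t_k)}{t_k}\,\frac k{\log J_k}\leq C_d\,k\,4^{-k},$$
where $C_d$ depends only on $d$. Let $\F_d$ act diagonally on $\prod_kX_k$, and let $f=\sup_kF_k$. Then $\int\Psi(f)<\infty$, and in particular $f$ is integrable. The events $\{\sup_ns_{2n}(F_k)\geq ck\}$ are independent and have probability at least $c$. By the Borel-Cantelli lemma, almost every point belongs to infinitely many of them. Hence $\limsup_ns_{2n}(f)=+\infty$ almost everywhere.
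\end{proof}

\noindent{\bf Problems.} (1) Find the analogue of the endpoint theorem for a non-tracial state. Step 2 in the proof of Theorem \ref{dom} uses that equivalent projections have the same trace.

(2) Does Corollary \ref{stein} hold without factorizability?

\end{document}
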